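\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\def\lan{\langle}
\def\ran{\rangle}
\def\e{\varepsilon}
\def\Om{\Omega}
\def\Ga{\Gamma}
\def\A{{\cal A}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\HH{{\cal H}}
\def\K{{\cal K}}
\def\LL{{\cal L}}
\def\N{{\cal N}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Tr{{\mathrm{Tr}}}
\def\dv{{\mathrm{div}}}
\def\Hess{{\mathrm{Hess}}}
\def\re{{\mathrm{Re}}\,}
\def\reg{{\mathrm{reg}}}
\def\irr{{\mathrm{irr}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\title{{\bf Non-existence of Two-dimensional Compact\\
Conformal Field Theories with $1<c<1+\delta$\\
and Curvature Rigidity for Light Fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is a $\delta>0$ such that no compact unitary
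two-dimensional conformal field theory has central charge in the interval
$(1,1+\delta)$. This settles, for theories satisfying Segal's axioms, the
conjecture of a ``desert'' above $c=1$. We assume neither rationality, nor
parity, nor a lower bound on the spectral gap. Our main tool is a rigidity
theorem for the diffusion generated by the fields of small dimension as $c$
decreases to $1$. It is derived from the almost singular vectors of the
Virasoro algebra.
\end{abstract}

\section{Introduction}

The first step in a classification of unitary conformal field theories in
two dimensions is to decide which central charges occur. Below $1$ this is
a matter of representation theory, which leaves only the values
$c=1-6/m(m+1)$ \cite{FQS}. The corresponding partition functions follow an
$A$-$D$-$E$ pattern \cite{CIZ}, and Kawahigashi and Longo \cite{KL}
classified the models themselves, as local conformal nets. At $c=1$ the
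compact theories, namely those with discrete spectrum and a unique vacuum,
were listed by Ginsparg \cite{G}, and Eberhardt and Levine \cite{EL} have
recently shown that the list is complete.

Above $1$ representation theory imposes no restriction. Nevertheless no
compact theory is known with $1<c<8/7$, although the central charges
accumulate at $1$ from below. According to an old conjecture, recorded in
\cite{KPV}, some interval $(1,1+\delta)$ contains no theory at all. The
opposite answer has also been advocated \cite{N}. The closest results are
numerical upper bounds on the lowest non-zero dimension $\Delta_1$. Crossing
symmetry excludes a range of values of $\Delta_1$ \cite{KPV,N} and leads to
$\Delta_1<0.17$ at $c=1.001$ \cite{N}, while integrality of the
multiplicities gives $\Delta_1<0.041$ at $c=1.003$ \cite{BLLT}. To our
knowledge not a single value $c>1$ has been excluded.

In this paper we prove the conjecture. Our setting is the Euclidean one of
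Segal \cite{S}, of which we need only spheres and tori, see
Section \ref{Sect2}. The proof consists of two incompatible statements about
a sequence of theories with $c\downarrow1$:
\begin{itemize}
\item[$(a)$] The ratio $\Delta_1/(c-1)$ stays bounded.
\item[$(b)$] The ratio $\Delta_1/(c-1)$ tends to infinity.
\end{itemize}
Point $(a)$ is a preliminary reduction that uses only the partition
function. The closing of the gap was suggested by the numerical work in
\cite{BLLT}. Point $(b)$ concerns the theories with very light fields, which
no upper bound on the gap can reach, and occupies most of the paper.

Kontsevich and Soibelman \cite{KS} proposed that the fields whose dimension
tends to zero become functions on a space of non-negative Ricci curvature.
Roggenkamp and Wendland \cite{RW} found that the minimal models give in this
way an interval with the weight $\sin^2x$, and Ooguri and Wang \cite{OW}
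studied the currents obtained by differentiating light fields. We construct
such a space from an arbitrary sequence violating $(b)$. At $c=1$ the Verma
module of weight zero has singular vectors at the levels $1,4,9,\dots$, so a
light field has descendants of very small norm at these levels. (For
boundary minimal models, rescaled vectors of this kind appear in
\cite{GRW}.) Their positivity makes products of functions smooth, and at
level four it gives the curvature-dimension inequality of hyperbolic
three-space. Crossing symmetry turns this inequality into an equality. As a
result the space is one-dimensional, with a weight of the form $\sinh^2x$ or
$e^{2x}$, and has infinite volume.

Infinite volume is not yet a contradiction, since the limit may describe a
region of very small vacuum probability. We therefore take the limit at the
largest volume at which light fields are found, and show that it produces
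light fields at a still larger one.

The conclusion is Theorem \ref{main}. Thus the classification problem for
$c<1+\delta$ reduces to the one for $c\le1$. Our argument is by compactness
and gives no numerical value for $\delta$. In particular we do not decide
whether $8/7$ is the next central charge.

\section{Compact theories and bounded vectors}\label{Sect2}

By a \emph{compact theory} with central charge $c$ we mean the following
data. They are the part of a unitary theory in the sense of \cite{S} that
concerns round discs on the sphere and on flat tori.
\begin{itemize}
\item \emph{States.} A Hilbert space $\HH$ carries two commuting unitary
positive energy representations $L_n,\bar L_n$ of the Virasoro algebra with
central charge $c$. Put $D=L_0+\bar L_0$, $J=L_0-\bar L_0$ and
$K=L_1+\bar L_1$. Then $e^{-tD}$ is of trace class for $t>0$, $\ker D$ is
spanned by a unit vector $\Om$, and $J$ has integer spectrum. An
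anti-unitary involution $\Theta$ fixes $\Om$ and commutes with
$L_n,\bar L_n$. Its fixed vectors are called \emph{real}.
\item \emph{Amplitudes.} Take finitely many disjoint closed round discs on
the Riemann sphere or on a flat torus, parametrized by the unit disc through
M\"obius maps (affine maps on the torus). To them corresponds a bounded
multilinear form on $\HH$, with one argument for each disc, depending only
on the isomorphism class of the configuration. M\"obius changes of
parameter are generated by $L_n,\bar L_n$ with $|n|\le1$, and a disc
carrying $\Om$ may be erased. The sphere with the parametrizations $qz$ and
$1/z$ gives $\lan\Theta w,q^{L_0}\bar q^{\bar L_0}v\ran$, and the empty
torus gives $\Tr\,q^{L_0-c/24}\bar q^{\bar L_0-c/24}$.
\item \emph{Sewing and unitarity.} Amplitudes factorize through $\HH$ along
round circles and along closed geodesics of the torus. Reflecting a
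configuration and applying $\Theta$ conjugates its amplitude, and reflection
symmetric configurations have non-negative amplitude.
\item \emph{Ward identities.} The operators $L_n,\bar L_n$ act on a disc by
contour integrals of the stress tensor, and the contours may be deformed.
\end{itemize}
The three-disc amplitude defines the fields $Y(v,z)$ as usual. We write
$\Delta_1$ for the least non-zero eigenvalue of $D$ and
\[
c=1+24a^2,\qquad a>0 .
\]
An eigenvector of $D$ with eigenvalue less than $1$ is a scalar primary.

We need an analogue of the supremum norm. A disc is called \emph{real} if it
is symmetric about the real axis.

\begin{definition}{\rm
For $v\in\HH$ place $v$ in the unit disc, and let $\|v\|_\infty\in[0,\infty]$
be the supremum of the norms of the bilinear forms associated with all pairs
of disjoint real discs in $\{|z|\ge2\}\cup\{\infty\}$. Set
\[
\|v\|_1=\sup_{\|w\|_\infty\le1}|\lan w,v\ran|,\qquad
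v*w=Y(4^{-D}v,-\tfrac12)Y(4^{-D}w,\tfrac12)\Om .
\]
}\end{definition}

The unit ball of $\|\cdot\|_\infty$ is closed and convex, contains $\Om$,
and is invariant under $\Theta$ and $(-1)^J$. It is also invariant under the
real M\"obius maps that send both $\{|z|<1\}$ and $\{|z|<2\}$ into
themselves. In particular $e^{-sD}$, $s\ge0$, contracts both norms. Taking
$\{|z|\ge4\}$ as one disc and putting $\Om$ in the other, we get
$\|4^{-D}v\|\le\|v\|_\infty$.

\begin{lemma}\label{prod}
We have $\|v*w\|_\infty\le\|v\|_\infty\|w\|_\infty$ and
$\|e^{-D}(v*w)\|_1\le\|v\|\|w\|$. Moreover $\|v*w\|$ is at most
$\|v\|_\infty\|w\|$ and at most $\|v\|\|w\|_\infty$.
\end{lemma}

\begin{proof}
Given two test discs, choose $y\in\R\cup\{\infty\}$ between them with
$|y|>2$. Cut along the circle through $0$ and $y$ orthogonal to $\R$. It has
distance $1/2$ from $\pm1/2$, so the amplitude is a product of two operators
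of norms at most $\|v\|_\infty$ and $\|w\|_\infty$. The other inequalities
are instances of the definition, the second one after the map
$z\mapsto1/z$.
\end{proof}

Identify $\HH$ with the state space of a half-plane, and let $A(v)$ be the
form given by the strip $|\re z|<1$ with $v$ inserted at $0$. Thus $A(\Om)$
is a positive contraction. With $y$ as above, the map $z\mapsto z/(1-z/y)$
sends the test discs to the two sides of this strip. Hence, for a point
insertion or a sufficiently small disc,
\begin{equation}\label{strip}
\text{each form defining $\|v\|_\infty$ is a compression of some
$A(e^{bK}v)$, $|b|\le\tfrac12$.}
\end{equation}

\begin{lemma}\label{finite}
A real scalar primary eigenvector $\varphi$ of $D$ has
$\|\varphi\|_\infty<\infty$.
\end{lemma}

\begin{proof}
Consider the square torus with $N\times N$ sites at spacing $2$, with $N$
even. For a finite energy vector $v$, let $Z_N(v)$ be the amplitude with $v$
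and its successive reflections at all the sites. Note that $Z_N(\Om)$ does
not depend on $N$. By reflection positivity and the chessboard estimate
\cite{FILS}, the amplitude of $v_1,\dots,v_k$ at distinct sites has modulus
at most $Z_N(\Om)^{1-k/N^2}\prod Z_N(v_i)^{1/N^2}$. The inequality
$\Tr\,T^{N/2}\le(\Tr\,T)^{N/2}$ for positive transfer operators, used in
both directions, gives $Z_N(v)\le Z_2(v)^{N^2/4}$.

As $N\to\infty$ the insertions occupy a relatively small disc, and the
amplitude divided by $Z_N(\Om)$ tends to the one on the sphere. The latter
is thus bounded by $\prod Z_2(v_i)^{1/4}$. For the dense set of vectors $\xi$
created by one insertion at distance $1$ from the boundary of the
half-plane, we obtain
$|\lan\xi,A(\varphi)^k\xi\ran|\le C_\xi Z_2(\varphi)^{k/4}$. Since
$A(\varphi)$ is symmetric, iteration of the Schwarz inequality gives
$\|A(\varphi)\|\le Z_2(\varphi)^{1/4}$. Now use (\ref{strip}).
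\end{proof}

Given $0<\e\le1/4$, put $P_t=e^{-tD/2\e}$ and $M=P_1-P_2$.

\begin{definition}{\rm
Let $\kappa>0$. A number $m>0$ is a \emph{$\kappa$-volume} if there is a
real $g$ with $\|g\|_\infty\le1$, $\|g\|_1\le m$ and $\|Mg\|^2\ge\kappa m$.
}\end{definition}

Since $\|Mg\|\le\|4^{-D}g\|\le1$, every $\kappa$-volume is at most
$1/\kappa$. The next lemma imitates the truncation method for Dirichlet
forms \cite{BCLS}, with convex projections in place of truncations.

\begin{lemma}\label{seed}
If there is a scalar primary of dimension $2\lambda\e$ with
$0<\lambda_0\le\lambda\le\lambda_1$, then there is a $\kappa$-volume, with
$\kappa$ depending only on $\lambda_0,\lambda_1$.
\end{lemma}

\begin{proof}
Let $\varphi$ be such a primary, chosen real. Let $f_s$ be the point nearest
to $s\varphi$ in the real unit ball of $\|\cdot\|_\infty$, and put
$r_s=s\varphi-f_s$. Then
$\|r_s\|_1=\lan f_s,r_s\ran\le s^2\|\varphi\|^2$. For large $s$ we have
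$r_s\ne0$, hence $\|r_s\|_1>0$ by Lemma \ref{finite}. After rescaling
$\varphi$ there is therefore an $m>0$ with
$\|r_s\|_1\le ms^2$ for all $s$ and $\|r_1\|_1\ge m/2$.

Put $g=f_1-f_4/4=r_4/4-r_1$, so that $\|g\|_\infty\le2$ and $\|g\|_1\le5m$.
We have $\lan f_4/4,g\ran\ge-\frac14\|r_1\|_1$ and
$\lan r_1,g\ran\ge\frac34\|r_1\|_1$. As $\varphi=g+f_4/4+r_1$, it follows
that $\lan\varphi,g\ran\ge m/4$.

For $N\ge1$ write $\varphi=f_N/N+\psi+Nr_{1/N}$. Then
$\psi=Nf_{1/N}-f_N/N=r_N/N-Nr_{1/N}$, so
$\|\psi\|^2\le\|\psi\|_\infty\|\psi\|_1\le4N^2m$. Pairing with $Mg$ gives
\[
(e^{-\lambda}-e^{-2\lambda})\,m/4\le 14m/N+2N\sqrt m\,\|Mg\| .
\]
Choose $N$ large and use the vector $g/2$.
\end{proof}

\section{Modular invariance and the lowest dimension}

We prove point $(a)$. As in \cite{EL}, we regard the spectrum as a self-dual
measure with integer masses. For other uses of integrality see
\cite{FL,BLLT}.

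\begin{theorem}\label{upper}
For a sequence of compact theories with $c\downarrow1$, the ratio
$\Delta_1/a^2$ is bounded.
\end{theorem}

\begin{proof}
Otherwise, along a subsequence, we can choose $R\to\infty$ with $aR\to0$ and
$R^2\Delta_1\to\infty$. Put $\chi_h(t)=e^{-2\pi th}$ for $h>0$ and
$\chi_0(t)=1-e^{-2\pi t}$, and let $F(t,s)=\sum\chi_h(t)\chi_{\bar h}(s)$,
summed over a basis of primaries. Modular invariance, continued to
independent $\tau$ and $\bar\tau$, says that
\begin{equation}\label{mod}
e^{2\pi a^2(t+s)}F(t,s)=(ts)^{-1/2}e^{2\pi a^2(1/t+1/s)}F(1/t,1/s).
\end{equation}
Since $\chi_h(2t)\le2\chi_h(t)$, halving $t$ or $s$ within $[a^2,a^{-2}]$
increases $F$ by at most a constant factor. We claim that, for each fixed
$\theta>0$,
\begin{equation}\label{counts}
\begin{gathered}
F(\theta R^2,\theta R^2)\to1,\qquad F(\theta R^2,1)\lesssim1,\\
F(\theta R^{-2},\theta R^{-2})\lesssim R^2,\qquad
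F(\theta R^{-2},1)\lesssim R .
\end{gathered}
\end{equation}
Let $t=\theta R^2$. The non-vacuum part of $F(t,t)$ is at most
$4e^{-\pi t\Delta_1}F(t/2,t/2)$, which is $o(F(t,t))$. This gives the first
claim. For fixed $s$, the terms of $F(t,s)$ with $\bar h\le h$ are
$O(F(t/2,t/2))$. The others have $\bar h\ge1$ and sum to at most
$e^{-\pi s}F(t,s/2)\le Ce^{-\pi s}F(t,s)$. So $F(t,s)$ is bounded for a
large fixed $s$, and by halving also for $s=1$. The last two claims follow
from (\ref{mod}).

Let $\rho_h$ be the sum of the unit masses at $\pm\sqrt{2(h-a^2)}$, with
$\rho_1$ subtracted if $h=0$, and put
$\rho=\sum\rho_h\otimes\rho_{\bar h}$. The coordinates of its atoms have
imaginary parts at most $b=\sqrt2a$ in modulus. Equation (\ref{mod}) reads
$\int g\,d\rho=\int\hat g\,d\rho$ for $g=e^{-\pi(tz_1^2+sz_2^2)}$. By
differentiating in $t,s$ and summing Taylor series, this Poisson formula
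extends to translates and modulations of Gaussians.

Write $\rho=\rho_\reg+\rho_\irr$, where $\rho_\reg$ comes from the primaries
with $h,\bar h>1$. It is a sum of unit masses in $\R^2$. To estimate
$\rho_\irr$, let $\sigma$ be the image of $\sum_{\bar h\le1}|\rho_h|$ under
the real part. The measure $\sum\chi_{\bar h}(1)\rho_h$ satisfies the
one-dimensional Poisson formula. Its part with $h\ge a^2$ is a positive
measure on $\R$, and the rest has total variation $O(F(R^2,1))=O(1)$. Hence,
for $a^2\le t\le R^2$,
\begin{equation}\label{thin}
\int e^{-\pi t(x-u)^2}d\sigma(x)\lesssim
1+t^{-1/2}\big(F(1/t,1)+e^{2\pi b|u|}\big).
\end{equation}
The same holds with $h$ and $\bar h$ exchanged. In particular the integral
of $e^{-\theta|\re z|^2/R^2}$ is $O(R)$ for $|\rho_\irr|$, while it is
$O(R^2)$ for $\rho_\reg$.

For $u\in\R^2$ put
$N_\bullet(u)=\int e^{-\pi R^2|\re z-u|^2}d|\rho_\bullet|(z)$ and
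$\omega(u)=e^{-2\pi|u|^2/R^2}$. By (\ref{thin}),
$N_\irr(u)\lesssim e^{2\pi b|u|}$. The Poisson formula for
$e^{-\pi R^2(z-u)^2}$ then gives $N_\reg(u)\lesssim e^{4\pi b|u|}$. Use
these bounds for one factor of $N_\bullet^2$ and integrate the other. Since
$bR\to0$, we find
\begin{equation}\label{pairs}
\int N_\reg^2\,\omega\lesssim1,\qquad\int N_\irr^2\,\omega\lesssim1/R .
\end{equation}

Now fix $T>0$, put $y_0=T/2\pi b$ and $y=(y_0,y_0)$, and consider
\[
\Psi(u)=\int e^{-\pi(z-y)^2/R^2+2\pi iz\cdot u}d\rho(z)
=R^2\int e^{-\pi R^2(z-u)^2+2\pi iy\cdot(u-z)}d\rho(z).
\]
The second expression is $O(R^2(N_\reg+e^{2T}N_\irr))$. By (\ref{pairs}),
$\limsup R^{-4}\int|\Psi|^2\omega$ is bounded independently of $T$.

In the first expression, the atoms of $\rho_\irr$ lie within distance $2$ of
the axes and $y_0/R\to\infty$. By (\ref{thin}) they contribute
$o(R)e^{4\pi b|u|}$, which is $o(R^2)$ in $L^2(\omega)$. For the regular
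part we expand the square. The Fourier transform of $\omega$ is positive, so
we may keep only the diagonal terms. These give
\[
\frac{R^2}2\int e^{-2\pi(z-y)^2/R^2}d\rho_\reg
=\frac{R^4}4\int e^{-\pi R^2z^2/2+2\pi iz\cdot y}d\rho+o(R^4)
=R^4(\cosh^2T+o(1)),
\]
because by (\ref{counts}) only the vacuum survives in the last integral. For
large $T$ this is a contradiction.
\end{proof}

\section{Almost singular vectors of Verma modules}

We recall two results of Feigin and Fuchs \cite{FF}. For an integer
$i\ge0$, the Verma module $M(1,i)$ is irreducible unless $i$ is a square.
The non-zero submodules of $M(1,j^2)$ form the chain $M(1,k^2)$, $k\ge j$.
All the composition factors are unitary. So on each of them
\[
\N=L_{-1}L_1+L_{-2}L_2
\]
is non-negative and vanishes only on the lowest weight line.

Next, the Ward identities determine a trilinear form on three Verma modules
placed at $\infty,1,0$, normalized to be $1$ on the lowest weight vectors.
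Its values are polynomials in the weights and in $a^2$, which we call
\emph{Ward polynomials}. For $h=(1-k^2)a^2$ the module $M(c,h)$ has a
singular vector $S_k=L_{-1}^{k^2}+\cdots$, depending polynomially on $a^2$.
Write $2a=\tau+\tau^{-1}$. The Ward polynomial of $S_k$ and two lowest
weight vectors, of weights $a^2-p^2$ and $h_3$, is
\begin{equation}\label{FF}
\pm\prod_{i,j}\Big(h_3-a^2+\big(p+\tfrac12(i\tau+j\tau^{-1})\big)^2\Big),
\qquad i,j\in\{1-k,3-k,\dots,k-1\}.
\end{equation}
For $a=0$ and weights $l^2,h_3$ this is
$\pm\prod_{i,j}\big(h_3-(l+\frac{i-j}2)^2\big)$.

In the next lemma $a^2$ and the weights have degree one, and
\[
\lambda_i=h_i/a^2,\qquad x=(\lambda_1+\lambda_2-\lambda_3)/2 .
\]

\begin{lemma}\label{almost}
There are vectors $u_k\in M(c,h)$ of level $k^2$, whose coefficients are
real polynomials in $h,a^2$, which equal $S_k$ for $h=a=0$ and have the
following properties.
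\begin{itemize}
\item[$(i)$] The squared norm of $u_k$ has no terms of degree less than $k$.
\item[$(ii)$] Let $q_k$ be the Ward polynomial of $u_k\in M(c,h_1)$,
$u_k\in M(c,h_2)$ and the lowest weight vector of $M(c,h_3)$, in any
positions. It has no terms of degree less than $k$. Its part of degree $k$
is $\pm\alpha_ka^{2k}Q_k(x,\lambda_1,\lambda_2)$, where $\alpha_k>0$ and
$Q_k$ is monic of degree $k$ in $x$. The sign is $(-1)^k$ if the two vectors
$u_k$ are at $1$ and $0$. The coefficient of $h_1^k$ in $q_k$ is non-zero.
\item[$(iii)$] We have $Q_1=x$, $\alpha_1=2$,
$Q_2=x^2-\frac13\lambda_1\lambda_2+2x$ and $\alpha_2=576$. One may take
$u_1=L_{-1}$ and
\begin{align*}
u_2={}&L_{-1}^4+(8a^2-4)L_{-2}L_{-1}^2+(8a^2+2)L_{-3}L_{-1}\\
&+h\big(\tfrac{16}3(1-a^2)L_{-2}^2-4L_{-4}\big).
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
At level $k^2$ of $M(1,0)$, zero is a simple eigenvalue of $\N$, with
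eigenvector $S_k$. Continue it to an eigenvector $u_k$ analytic in
$(h,a^2)$. For $r\le k$, on the line $h=(1-r^2)a^2$, the submodule generated
by $S_r$ varies continuously, is invariant under $\N$, and contains $S_k$ at
the origin. Hence it contains $u_k$ near the origin. The squared norm of
$u_k$ thus vanishes on $k$ distinct lines, which gives $(i)$.

Substitute $h_i=a^2(1-R_i)$. The coefficient of $a^{2d}$ in $q_k$ is a
polynomial $p(R_1,R_2,R_3)$ of degree at most $d$. By the factors with $i=j$
in (\ref{FF}),
\begin{equation}\label{zeros}
p(r^2,s^2,(s+i)^2)=0=p(s^2,r^2,(s+i)^2)
\end{equation}
for all $s$, $1\le r\le k$ and $i\in\{1-r,3-r,\dots,r-1\}$. If $d<k$, then
$p(k^2,s^2,\cdot)$ has too many roots, so $R_1-k^2$ divides $p$. The
quotient satisfies the first set of conditions for $k-1$, and by induction
$p=0$. If $d=k$ and the coefficient of $R_3^k$ vanishes, then
$(R_1-k^2)(R_2-k^2)$ divides $p$, and again $p=0$. So for $d=k$ the
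conditions (\ref{zeros}) determine $p$ from this coefficient.

To compute it, let $h_1=h_2=a=0$. Then $u_k=S_k$ is a lowest weight vector
of weight $k^2$, and two applications of (\ref{FF}) give
\[
(-1)^kq_k=\prod_{i,j}\Big(h_3-\big(\tfrac{i-j}2\big)^2\Big)
\Big(h_3-\big(k+\tfrac{i-j}2\big)^2\Big).
\]
The lowest term is a positive multiple of $(-h_3)^k$. It is $-h_3$ for $k=1$
and $144h_3^2$ for $k=2$. Moreover $p(s^2,k^2,R_3)$ is a non-zero multiple
of $\prod_i(R_3-(s+i)^2)$, so $R_1^k$ occurs in $p$. This proves $(ii)$.
Replacing $u_k$ by its Taylor polynomial of degree $k$ affects neither $(i)$
nor $(ii)$.

For the vector in $(iii)$ the commutation relations give
\begin{equation}\label{defect}
\begin{aligned}
L_1u_2&=8(h+3a^2)(L_{-1}^2+2L_{-2})L_{-1},\\
L_2u_2&=(h+3a^2)\big((20+32a^2)L_{-1}^2+\tfrac{128}3(1-a^2)hL_{-2}\big).
\end{aligned}
\end{equation}
So it equals $S_2$ for $h=-3a^2$, and it descends from $S_1$ for $h=0$. The
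preceding argument therefore applies to it. The stated $Q_1,Q_2$ satisfy
(\ref{zeros}), which identifies them.
\end{proof}

\section{Light fields and their four-point functions}\label{Sect5}

From now on we suppose given a sequence of compact theories with
$c\downarrow1$ and $\Delta_1\le C_0a^2$. Let $2h_*$ be the largest
eigenvalue of $D$ not exceeding $C_0a^2$. After passing to a subsequence we
are in one of two cases.
\begin{itemize}
\item[] Case I. The ratio $h_*/a^2$ has a positive limit. We put $\e=a^2$.
\item[] Case II. The ratio $h_*/a^2$ tends to zero. We put $\e=h_*$.
\end{itemize}
Fix $\kappa>0$ small enough for Lemma \ref{seed}, and smaller than an
absolute constant to be specified in Section \ref{Sect7}. In each theory
choose a $\kappa$-volume $m$ that is at least half the supremum of all
$\kappa$-volumes, and put
\[
|v|=\|v\|/\sqrt m .
\]
We suppress the index of the sequence and take limits along a fixed free
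ultrafilter.

A sequence $f$ is \emph{bounded} if $\|f\|_\infty+|f|=O(1)$. It is
\emph{smooth} if it is a finite sum of sequences $\int\chi(t)P_tw\,dt$,
where $w$ is real and bounded and the real functions $\chi$ stay in a
bounded subset of $C_c^\infty(0,\infty)$. Smooth sequences are bounded. They
are preserved by $P_t$, by $\LL=-D/2\e$, and by $e^{sD}$ and
$(e^{sD}-1)/\e$ for fixed real $s$. A sequence $v$ is \emph{negligible} if
$|e^{sD}v|=O(\e^k)$ for all $s,k$. The part of a smooth $f$ with $D\ge1/2$
is negligible, hence so are $Jf$, $L_nf$ and $\bar L_nf$ for $n\ge1$.

In this section $f,g,h,k$ denote smooth sequences when they stand for
vectors. The letter $X$ denotes a polynomial in the $L_{-n},\bar L_{-n}$,
$n\ge1$, of fixed level and with bounded coefficients.

\begin{lemma}\label{desc}
Insert $Xf$ at a real point, in a fixed real M\"obius coordinate. For two
fixed disjoint real discs avoiding that point, the resulting bilinear form
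has norm $O(1)$.
\end{lemma}

\begin{proof}
For $X=1$ write $f=e^{-sD}(e^{sD}f)$ with $s$ large and use the definition
of $\|\cdot\|_\infty$. To add a factor $L_{-n}$, apply the induction
hypothesis to slightly larger discs, and move the contour into the two
annuli between the old and the new discs. The operators so obtained are
uniformly bounded, by the linear energy bounds for the Virasoro algebra
\cite{GW}.
\end{proof}

Put $\Phi(v,w)=Y(v,1)w$. For $r<1$ the lemma bounds $|r^D\Phi(Xf,w)|$ and
$|r^D\Phi(w,Xf)|$ by $C|e^{sD}w|$, with $s$ depending on $r$. So negligible
terms may be discarded, one entry at a time. In particular we may apply Ward
polynomials to smooth sequences as if they were scalar primaries, reading
the weight $h_f$ of $f$ as the operator $-\e\LL$ acting on $f$. With this
convention $|L_{-1}f|=O(\e^{1/2})$ and $|L_{-1}\bar L_{-1}f|=O(\e)$. In
Case I we also have $|u_kf|=O(\e^{k/2})$.

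Let $\K$ be the closed span of the sequences of bounded energy in the
ultraproduct of the spaces $(\HH,|\cdot|)$. It carries two commuting unitary
Virasoro representations with $c=1$. If $|r^D\Phi(v,w)|=O(1)$ for all $r<1$,
there is a limit $\xi(v,w)$ with $r^D\xi(v,w)\in\K$. We write $\xi_j(v,w)$
for its component of weights $(j,0)$. The vector $\xi(f,g)$ is annihilated
by $L_{-1}$ and $\bar L_{-1}$, so it has weights $(0,0)$. We denote it by
$fg$.

Let $\K_0\subset\K$ be the subspace on which $P_t$ is strongly continuous
at $t=0$. Its generator is again written $\LL$, and
$\E(u,v)=-\lan u,\LL v\ran$.

\begin{lemma}\label{smooth}
Let $k\ge0$ be an integer, with $k\le2$ in Case II. Let $\Pi_0$ be the
spectral projection of $D$ for a sufficiently small fixed interval
$[0,\eta]$. Then $|(D/\e)^{k/2}\Pi_0\Phi(f,g)|=O(1)$. In particular
$fg\in\K_0$ lies in the domain of $(-\LL)^{k/2}$.
\end{lemma}

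\begin{proof}
In Case I, Lemmas \ref{almost} and \ref{desc} give, for $v=\Pi_0v$,
\[
|\lan u_kv,Y(f,1)u_kg\ran|\lesssim\|(D+\e)^{k/2}v\|\,\e^{k/2}\sqrt m .
\]
The left side is computed by $q_k$. The terms of $q_k$ involving only $h_v$
sum to $h_v^k$ times a function bounded away from zero. Each of the others
is $O(\e(h_v+\e)^{k-1})$, with $f,g$ replaced by other smooth sequences
$f',g'$. Hence
\[
|(1+D/\e)^{k/2}\Pi_0\Phi(f,g)|\lesssim
1+\sum|(1+D/\e)^{k/2-1}\Pi_0\Phi(f',g')| ,
\]
and we conclude by induction. In Case II use $L_{-1}$ and
$L_{-1}\bar L_{-1}$ in place of $u_1$ and $u_2$. Their norms and Ward
polynomials do not involve $a$.
\end{proof}

Define the iterated gradients by $\Ga_0(f,g)=fg$ and
\[
2\Ga_{j+1}(f,g)=\LL\Ga_j(f,g)-\Ga_j(\LL f,g)-\Ga_j(f,\LL g).
\]
We write $\Ga=\Ga_1$ and $\Ga_j(f)=\Ga_j(f,f)$. For a polynomial $Q$ in
$x,\lambda_1,\lambda_2$ we define $Q(f)$ by replacing
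$x^j\lambda_1^p\lambda_2^q$ with $\Ga_j((-\LL)^pf,(-\LL)^qf)$. Thus
\[
Q_2(f)=\Ga_2(f)-\tfrac13(\LL f)^2+2\Ga(f).
\]

\begin{lemma}\label{select}
In Case I, let $j>0$ be an integer that is not a square. Any limit of
$\Phi(Xf,X'g)$, multiplied by scalars bounded by a power of $1/\e$, is
orthogonal to the primaries of weights $(j,0)$ in $\K$.
\end{lemma}

\begin{proof}
Let $\Pi$ project onto the primaries of $\HH$ with weights within $1/4$ of
$(j,0)$. We have $|\Pi\Phi(f,u_kg)|=O(\e^{k/2})$. For $h_f=h_g=a=0$ the Ward
polynomial vanishes only at squares, by (\ref{FF}). Hence
$|\Pi\Phi(f,g)|\lesssim\e^{k/2}+\e\sum|\Pi\Phi(f',g')|$. Iterating, and
letting $k$ grow, we see that $\Pi\Phi(f,g)$ is negligible. So is
$\Pi\Phi(Xf,X'g)$.

The orthogonal complement of the primaries, among the vectors with weights
near $(j,0)$, consists of descendants of primaries with weights near
$(i,0)$, $0\le i<j$. The operator $\N$ is invertible on the weight $j$ space
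of $M(1,i)$. By continuity of eigenvalues it is bounded below on this
complement. So every primary of weights $(j,0)$ in $\K$ is represented by a
sequence in the range of $\Pi$.
\end{proof}

The \emph{basic fields} are the sequences
\[
f,\qquad df=\frac{L_{-1}f}{\sqrt{2\e}},\qquad
\bar df=\frac{\bar L_{-1}f}{\sqrt{2\e}},\qquad
Wf=-\frac{u_2f}{24\e},
\]
the last one in Case I only. They have $|v|=O(1)$. We assign them the
weights $(n,\bar n)=(0,0),(1,0),(0,1),(4,0)$ and the spins $J_v=n-\bar n$.
If they were exactly primary with these weights, $\xi=\Phi(v,w)$ would
satisfy
\begin{gather}
L_p\xi=(L_0+pn_v-n_w)\xi,\qquad
\bar L_p\xi=(\bar L_0+p\bar n_v-\bar n_w)\xi\qquad(p\ge1),\label{ward}\\
\xi(v,w)=e^{L_{-1}+\bar L_{-1}}(-1)^{J-J_v-J_w}\xi(w,v).\label{skew}
\end{gather}
The four-point function would be
\[
G_{1234}(z,\bar z)=(-1)^{J_2}\lan\xi(v_2,v_1),
z^{L_0-n_3-n_4}\bar z^{\bar L_0-\bar n_3-\bar n_4}\xi(v_3,v_4)\ran ,
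\]
and it would obey the crossing relation
\begin{equation}\label{cross}
G_{1234}(z,\bar z)=(-1)^{J_1+J_2+J_3+J_4}G_{1432}(1-z,1-\bar z),
\qquad 0<z,\bar z<1 .
\end{equation}

\begin{proposition}\label{four}
For all basic fields $v,w$ the limit $\xi(v,w)$ exists. These limits satisfy
{\rm(\ref{ward})--(\ref{cross})}. If $\bar n_v=\bar n_w=0$, then
$\xi(v,w)=\sum_j\xi_j(v,w)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the errors.} Call a sum of sequences $\sqrt\e Xv$, with $v$ of
the form $f$, $df$ or $\bar df$, a \emph{defect}. Let $v$ be basic. By
(\ref{defect}), the vectors $L_pv$, $(L_0-n)v$, their barred analogues,
$e^{sK}v-v$ and $e^{sD}v-e^{s(n+\bar n)}v$ are defects up to negligible
terms. These operations also preserve defects.

Thus (\ref{ward}) and (\ref{skew}) hold for $\Phi$ up to vectors $\Phi$ with
a defect as an entry. The same is true of (\ref{cross}) at $z=\bar z$, where
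only real M\"obius maps are involved: the errors are scalar products in
which some $\Phi$ has a defect as an entry. It is also true of each
derivative of (\ref{cross}) at $z=\bar z$. Indeed derivatives are
insertions of $L_{-1}$ and $\bar L_{-1}$, and
\[
zY(L_{-1}v,z)w=L_0Y(v,z)w-Y(L_0v,z)w-Y(v,z)L_0w .
\]
A defect has the form $Xf$. So by Lemma \ref{desc} all error vectors have
$|r^D\Phi|=O(1)$. In any limit in which they tend to zero, the three
relations hold, the last one for independent $z,\bar z$ by analyticity.

\emph{Step 2: two standard facts.} Let $\xi=\sum\xi_j$ satisfy (\ref{ward}).
Then $\lan\xi,z^{L_0}\xi\ran$ continues analytically to
$\C\setminus[1,\infty)$, as in \cite{PRER}. To see this put
$z=4\varrho/(1+\varrho)^2$ and $\psi=e^{-L_{-1}}2^{L_0}\xi$. By M\"obius
covariance the function equals $\lan\psi,\varrho^{L_0}\psi\ran$, up to
powers of $1\pm\varrho$. This series has non-negative coefficients and
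continues along $(0,1)$. By Pringsheim's theorem it converges for
$|\varrho|<1$.

Secondly, by (\ref{skew}) only M\"obius families of even weight occur in a
vector $\xi(v,v)$ of this kind. Hence $\lan\xi(v,v),z^{L_0}\xi(w,w)\ran$ is
invariant under $z\mapsto z/(z-1)$.

\emph{Step 3: boundedness of $\Phi(v,v)$.} Let $v=df$ or $v=Wf$, and put
$\Lambda=|2^{-D/2}\Phi(v,v)|$. Crossing at $z=\bar z=r^2$ gives
$|r^D\Phi(v,v)|\lesssim\Lambda+1$ for every $r<1$. Suppose that
$\Lambda\to\infty$. Then $\Phi(v,v)/\Lambda$ has a limit $\xi\ne0$
satisfying the three relations. The function $G(1/2,\bar z)$ is monotone and
invariant under $\bar z\mapsto1-\bar z$. So it is constant, and
$\xi=\sum\xi_j$. By Lemmas \ref{almost} and \ref{smooth} we have
$|\Pi_0\Phi(v,v)|=O(1)$. Hence $\xi_0=0$, and $\xi_1=0$ by (\ref{skew}).

If $v=df$, then $-G=\sum_{j\ge2}\|\xi_j\|^2z^{j-2}$ is again monotone and
symmetric, so $\xi=\xi_2$. But (\ref{skew}) gives $L_{-1}\xi_2=2\xi_3=0$.
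Thus $\xi=0$, a contradiction.

If $v=Wf$, then $\xi_2$ is primary by (\ref{ward}). It vanishes by
Lemma \ref{select}, and so does $\xi_3$. By Step 2 and crossing,
$z^4(1-z)^4G(z)$ is a polynomial of degree at most $4$, invariant under the
permutations of $0,1,\infty$. It is therefore a multiple of $(1-z+z^2)^2$.
So $\xi_4\ne0$ and
\[
G(z)=\|\xi_4\|^2z^{-4}(1+2z+5z^2+\cdots).
\]
On the other hand $\xi_4$ is primary, and by (\ref{ward}) and
Lemma \ref{select} the vector $\xi_6$ descends from it. Hence
$\|\xi_6\|^2/\|\xi_4\|^2$ is the level two coefficient of the Virasoro
block,
\[
\frac{h(h+1)^2}{4(2h+1)}+
2\Big(n+\frac{h(h-1)}{2(2h+1)}\Big)^2\Big/\Big(c+\frac{2h(8h-5)}{2h+1}\Big),
\]
at $h=n=4$, $c=1$. This is $113/25$ and not $5$, a contradiction. So
$\Lambda=O(1)$. The field $\bar df$ is treated as $df$.

\emph{Step 4: conclusion.} Crossing for $G_{wvvw}$ now bounds $\Phi(v,w)$ in
terms of $\Phi(v,v)$ and $\Phi(w,w)$. Commuting $X$ through $Y(v,1)$, with
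errors $O(1)$, bounds $\Phi(v,Xw)$. So the error vectors with a defect in
the second entry are $O(\sqrt\e)$. By skew-symmetry the same holds for the
first entry when $r$ is small. These errors then tend to zero for all $r<1$,
because $\log|r^D\Phi|$ is convex in $\log r$. If both entries are defects,
Lemma \ref{desc} gives $O(\sqrt\e)$ directly. Hence the three relations
hold in the limit.

The monotonicity argument of Step 3 shows that $\bar L_0\xi(v,v)=0$ when
$\bar n_v=0$. Then $G_{wvvw}$ is independent of $\bar z$, which gives the
last assertion.
\end{proof}

Put $g\,df=\xi_1(df,g)$. Since $\|df\|^2=\E(f,f)$ in $\K$, the map $d$
extends to the form domain of $\LL$ in the closure of the smooth classes.

\begin{proposition}\label{ident}
The expressions $\lan f,gh\ran$ and $\lan fg,hk\ran$ are symmetric in all
their arguments. We have $d(fg)=g\,df+f\,dg$ and
\begin{equation}\label{forms}
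\lan g\,df,k\,dh\ran=\lan\Ga(f,h),gk\ran,\qquad
\lan dh,g\,df\ran=\lan\Ga(f,h),g\ran .
\end{equation}
In Case I, moreover,
\begin{equation}\label{key}
\lan\Ga(f),Q_2(f)\ran=
\tfrac32\,\big\|\tfrac12d\Ga(f)-\tfrac13\LL f\,df\big\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
The symmetries follow from (\ref{skew}), (\ref{cross}) and the hermiticity
of $Y(g,1)$ up to negligible terms. By Lemmas \ref{almost} and \ref{smooth},
\[
\xi_0(df,dh)=-\Ga(f,h),\qquad\xi_0(Wf,Wf)=Q_2(f).
\]
Crossing gives
$\lan\xi(df,g),z^{L_0-1}\xi(dh,k)\ran=\lan\Ga(f,h),gk\ran(1-z)^{-2}$. This
shows that $\xi_0(df,g)=0$ and proves the first formula in (\ref{forms}).
The second is the level one Ward identity. The Leibniz rule is the component
of weights $(1,0)$ of
$L_{-1}\Phi(f,g)=\Phi(L_{-1}f,g)+\Phi(f,L_{-1}g)$, combined with
(\ref{skew}).

To prove (\ref{key}) let $\xi=\xi(df,Wf)$ and
$\beta_0=\lan\Ga(f),Q_2(f)\ran$. By crossing and Step 2 above, the function
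$\sum\|\xi_j\|^2z^{j-4}$ is meromorphic near $z=1$, with leading term
$\beta_0(1-z)^{-2}$, and is invariant under $z\mapsto1/z$. It also
continues to $\C\setminus[1,\infty)$, with a pole only at $0$. So it equals
$\beta_0z(1-z)^{-2}$ plus a Laurent polynomial invariant under
$z\mapsto1/z$. Comparing the coefficients of $z$ and $z^{-1}$, we get
\[
\beta_0=\|\xi_5\|^2-\|\xi_3\|^2 .
\]

Here (\ref{ward}) reads $L_p\xi_j=(j-4)\xi_{j-p}$. A vector of weight zero
is orthogonal to the range of $L_1$, so $\xi_0=0$. For the same reason, with
$\bar L_1$ in place of $L_1$, we have $\xi_4(\bar df,Wf)=0$. Up to
negligible terms, $\Phi((L_{-1}-\bar L_{-1})f,Wf)=(J-4)\Phi(f,Wf)$, which
has no component of spin $4$. Hence $\xi_4=0$ as well.

By Lemma \ref{select} it follows that $\xi_2,\dots,\xi_5$ lie in the
irreducible module generated by $\xi_1$, where they are determined by
(\ref{ward}). So $\beta_0$ is a universal multiple of $\|\xi_1\|^2$. We read
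off the multiple from the $U(1)$ current algebra,
$[J_p,J_q]=p\delta_{p+q,0}$. Its weight four primary is
$w=(J_{-1}^4-2J_{-3}J_{-1}+\frac32J_{-2}^2)\Om$, and the vectors $J_{4-j}w$
satisfy the same conditions. Since
$\|J_{-1}w\|^2-\|J_1w\|^2=\|w\|^2=54$ and $\|J_3w\|^2=36$, we obtain
$\beta_0=\frac32\|\xi_1\|^2$.

It remains to identify $\xi_1$. Let $\Pi_1$ project onto the weights
$(1+\gamma,\gamma)$ with $2\gamma\le\eta$. The Ward identities give
\[
\Pi_1\Phi(f,Xg)=p_X\,\Pi_1\Phi(f,g)+p_X'\,L_{-1}\Pi_0\Phi(f,g),
\]
where $p_X,p_X'$ are polynomials in $\gamma,h_f,h_g$. Put
$s=h_f+h_g-\gamma$. Removing the leftmost factor $L_{-n}$, in front of a
descendant of level $N$, gives a factor $s-1+N+(n-1)h_f$ for $\Pi_1$ and
$s+N+(n-1)h_f$ for $\Pi_0$. For $\Pi_1$ and $n=1$ there is also a term
$L_{-1}\Pi_0$. The lowest order terms are therefore
\[
\begin{array}{c|ccccc}
X&L_{-1}^4&L_{-2}L_{-1}^2&L_{-3}L_{-1}&L_{-2}^2&L_{-4}\\ \hline
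p_X&-2s&-s&-s-2h_f&-1&-1\\
p_X'&8s&2s&s+2h_f&0&0
\end{array}
\]
Replacing $f$ by $L_{-1}f$ multiplies by $-3-s$. Up to coefficients of
degree at least two, $\Pi_1\Phi(L_{-1}f,u_2g)$ is thus
\[
(12h_f+4h_g)\,\Pi_1\Phi(f,g)+(6\gamma-18h_f-6h_g)\,L_{-1}\Pi_0\Phi(f,g).
\]
Also $\Pi_1\Phi(L_{-1}f,g)=(1-s)\Pi_1\Phi(f,g)$, so
$\Pi_1\Phi(f,g)/\sqrt{2\e}$ tends to $g\,df$.

Now let $g=f$ and divide by $\e^{3/2}$. The omitted multiples of
$L_{-1}\Pi_0\Phi$ tend to zero by Lemma \ref{smooth}. So do the terms
$\gamma^j\Pi_1\Phi(f,f)$ with $j\ge2$, since skew-symmetry gives
$\Pi_1\Phi(f,f)=\frac12L_{-1}\Pi_0\Phi(f,f)$ up to negligible terms. The
remaining ones are $O(\eta+\e)$, and $\eta$ is arbitrary. We conclude that
\[
24\,\xi_1=12f\,d\LL f+4\LL f\,df+6\,d\LL(f^2)-24\,d(f\LL f)
=12\,d\Ga(f)-8\LL f\,df .\qedhere
\]
\end{proof}

\section{The limit diffusion and its curvature}

Let $\D$ be the space of bounded sequences whose class lies in $\K_0$, and
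put
\[
v\circ w=e^{-D/\sqrt\e}(v*w).
\]
For smooth $f,g$ the class of $f\circ g$ is $fg$, by Lemma \ref{smooth}.
Every real element of $\D$ is approximated in $|\cdot|$ by smooth sequences
with the same bound on $\|\cdot\|_\infty$. By Lemma \ref{prod} and
Proposition \ref{ident}, the classes of $\D$ therefore form a commutative
associative algebra, in which multiplication by a real element is bounded
and symmetric. The product with $\Om$ acts as the identity on classes.

Let $\D_1\subset\D$ consist of the sequences with $\|f\|_1=O(m)$. It is
invariant under $P_t$ and contains all products. It also contains $Mg$, for
the vector $g$ attached to the $\kappa$-volume $m$. The class of $Mg$ is
non-zero and orthogonal to $\ker\LL$. Hence $\LL\ne0$ on the closure of
$\D_1$ in $\K$.

\begin{proposition}\label{space}
The closure of $\D_1$ is a space $L^2(\mu)$, in which $\D_1$ is a dense
algebra of bounded functions. Let $F$ be real and even, with $F(0)=0$ and
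$1-F\in C_c^\infty(\R)$. There is a constant $C_F$, depending only on $F$,
such that for every real $v\in L^2(\mu)$ the function $F(v)$ is an
$L^2$-limit of classes of real sequences in $\D$ with
$\|\cdot\|_\infty\le C_F$.
\end{proposition}

\begin{proof}
Let $f\in\D$ be real. We may assume that $(-1)^Jf=f$. Replace $f$ by
\[
2e^{-D/\sqrt\e}\int_{-1/4}^{1/4}e^{bK}e^{-D}f\,db ,
\]
which is bounded and has the same class and the same symmetries. Now
$e^{bK}$ only shifts the interval of integration by $be^{-1/\sqrt\e}$. So
$\|A(e^{bK}f)-A(f)\|\to0$ uniformly for $|b|\le1/2$. The operator $A=A(f)$
is self-adjoint, with $\|A\|\le C$, and $E=A(\Om)$ satisfies $0\le E\le1$.
For a unit vector $\xi$ and real $\theta$ we have
$\re\lan\xi,i\theta A\xi\ran=0$, whence
\[
\|(E+i\theta A)\xi\|^2\le\|E\xi\|^2+\|(1-E)\xi\|^2+2\theta^2\|A\xi\|^2
\le1+2C^2\theta^2 .
\]
By (\ref{strip}), $\lim\|\Om+i\theta f\|_\infty^2\le1+2C^2\theta^2$. For any
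real $N$ and large $k$, a $k$-fold product of $\Om+iNf/k$ therefore has
$\|\cdot\|_\infty\le2$. After subtracting $\Om$, its class is
$(1+iNf/k)^k-1$.

By the theory of commutative Hilbert algebras \cite{D}, the closure of
$\D_1$ is the sum of a space $L^2(\mu)$, spanned by the products, and a
subspace annihilated by all multiplications. Decompose a real $f\in\D_1$
accordingly as $f_1+f_0$. The imaginary parts of the above classes converge
to $\sin Nf_1+Nf_0$ as $k\to\infty$. Pairing with $f$ gives
\[
N\|f_0\|^2+\int f_1\sin Nf_1\,d\mu\le2\lim\|f\|_1/m .
\]
The integral is $o(N)$, so $f_0=0$.

Finally write $F(x)=\int(1-\cos Nx)\psi(N)\,dN$ with a Schwartz function
$\psi$. The real parts of the same products give the last assertion for
$v\in\D_1$, with $C_F=4\int|\psi|$. It extends to all $v$ because $F$ is
Lipschitz.
\end{proof}

From now on all functions are real, and integrals are taken with respect to
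$\mu$. By the Leibniz rule and (\ref{forms}),
\[
\E(fg,hk)=\int\big(gk\Ga(f,h)+gh\Ga(f,k)+fk\Ga(g,h)+fh\Ga(g,k)\big)
\]
for smooth classes. Inserting the definition of $\Ga$, we obtain
\begin{multline}\label{leib}
\E(fg,hk)+\E(fh,gk)+\E(fk,gh)\\
=\E(f,ghk)+\E(g,fhk)+\E(h,fgk)+\E(k,fgh).
\end{multline}

This disposes of Case II. There $D/2\e$ has no spectrum between $1$ and a
number tending to infinity, so $\LL$ is bounded. Then (\ref{leib}) extends,
one argument at a time, to $L^2\cap L^\infty$. For an indicator function
$p\in L^2$ it reads $3\E(p,p)=4\E(p,p)$. Hence $\LL=0$, a contradiction.
\emph{We are thus in Case I.}

Let $\A$ be the space of functions $f$ with $\LL^jf\in L^2\cap L^\infty$ for
all $j\ge0$, with the corresponding norms. It contains the smooth classes
obtained from $\D_1$. These are dense in it for the norms
$\|\LL^jf\|_2$. The next proof uses the semigroup method for iterated
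gradients, see \cite{Le,BGL}.

\begin{proposition}\label{alg}
The semigroup $P_t$ is sub-Markovian. The space $\A$ is an algebra, stable
under smooth functions vanishing at $0$, and $\Ga$ is a derivation in each
variable. For $f\in\A$ we have $\Ga(f)\ge0$, $\Ga_2(f)\ge0$, $Q_2(f)\ge0$
and $\E(f,f)=\int\Ga(f)$. Moreover $\Ga(f)=0$ almost everywhere on
$\{f=0\}$.
\end{proposition}

\begin{proof}
Let $f,h$ be smooth, with $(-1)^Jh=h$, and put $v^\dagger=(-1)^J\Theta v$.
Reflection in the imaginary axis gives
$\lan P_t(h\circ h),v^\dagger\circ v\ran\ge0$. Taking $v=f$ shows that $P_t$
preserves positivity. Taking $v=u_kf$ and $v=u_k\bar L_{-1}f$, and using
Lemmas \ref{almost} and \ref{smooth}, we get
\begin{equation}\label{pos}
Q_k(f)\ge0,\qquad(xQ_k)(f)\ge0\qquad(k\ge0),
\end{equation}
where $Q_0=1$. For every polynomial $Q$,
\begin{equation}\label{interp}
\tfrac d{ds}P_sQ(P_{t-s}f)=2P_s(xQ)(P_{t-s}f).
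\end{equation}
With $Q=1$ this gives $(P_tf)^2\le P_t(f^2)$, which extends to
$L^2\cap L^\infty$. So $P_t$ contracts $L^{2^j}$ for all $j\ge1$, hence
$L^\infty$. By density, (\ref{pos}) holds for all $f\in\A$ when tested
against non-negative elements of $\A$.

Suppose that $\Ga_j:\A\times\A\to L^2\cap L^\infty$ is continuous for
$j\le k$. The difference $Q_{k+1}-xQ_k$ involves only these $\Ga_j$. By
(\ref{interp}) for $Q_k$, the integral $\int_0^tP_sQ_{k+1}(P_{t-s}f)\,ds$ is
bounded in $L^2\cap L^\infty$, for $t\le1$, by the square of a continuous
norm of $f$. The integrand is non-negative and increasing in $s$, by
(\ref{pos}) and (\ref{interp}). So $Q_{k+1}(P_tf)=O(1+1/t)$ for all $t>0$.
Now $Q_{k+1}^{1/2}$ is a seminorm and
$f=\int_0^\infty e^{-t}P_t(1-\LL)f\,dt$. Since $t^{-1/2}$ is integrable at
$0$, the hypothesis follows for $k+1$. By induction $\A$ is an algebra.

Identity (\ref{leib}) now extends to $\A$, one argument at a time. It is the
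derivation property of $\Ga$, tested against $k$. The chain rule and the
stability under smooth functions follow by polynomial approximation.

The sub-Markov property gives $\int\Ga(f)\le\E(f,f)$. The derivation
property and the symmetry of $\LL$ give $\E(g,f)=\int\Ga(g,f)$ when $g$ is a
product. Take $g=fF(f/\eta)$, with $F$ as in Proposition \ref{space}, and
let $\eta\to0$. We get $\E(f,f)=\int_{f\ne0}\Ga(f)$, which proves the last
two assertions.
\end{proof}

Let $\Sigma$ be the spectrum of the uniform closure of $\A$. We regard $\A$
as an algebra of continuous functions on $\Sigma$ vanishing at infinity, and
$\mu$ as a Radon measure with full support. At each point $\Ga$ is a
positive semi-definite form, and we write $\nabla f$ for the class of $f$
modulo its kernel. Let $U\subset\Sigma$ be the open set where $\Ga\ne0$. A
function on $U$ is called smooth if it agrees locally with elements of $\A$.
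By the chain rule, $\LL$ and $\Ga$ act on such functions.

\begin{proposition}\label{ricc}
Locally on $U$ there are a derivation $\partial g=g'$ and a smooth function
$\beta$, unique up to a common sign, such that
\[
\Ga(g,h)=g'h',\qquad\LL g=g''+\beta g',\qquad
\beta'=2-\tfrac12\beta^2\le0 .
\]
With $s(g)=g''-\frac12\beta g'$ we have $Q_2(g)=\frac23s(g)^2$.
\end{proposition}

\begin{proof}
We use Bakry's self-improvement argument \cite{B}. Put
\begin{gather*}
2\Hess_f(g,h)=\Ga(g,\Ga(f,h))+\Ga(h,\Ga(f,g))-\Ga(f,\Ga(g,h)),\\
H_f=\tfrac12\nabla\Ga(f)-\tfrac13\LL f\,\nabla f .
\end{gather*}
Fix $y\in\Sigma$. By the chain rule, the value at $y$ of $Q_2$ on
$f+t(g-g(y))(h-h(y))$ is
\[
Q_2(f)+4t\big(\Hess_f(g,h)-\tfrac13\LL f\,\Ga(g,h)\big)
+t^2\big(2\Ga(g)\Ga(h)+\tfrac23\Ga(g,h)^2\big).
\]
Take $g=f$, and $h$ with $\nabla h=H_f$ at $y$. Positivity for all $t$ gives
\begin{equation}\label{kato}
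2|H_f|^4\le Q_2(f)\big(\Ga(f)|H_f|^2+\tfrac13(\nabla f\cdot H_f)^2\big).
\end{equation}
In particular $\frac32|H_f|^2\le\Ga(f)Q_2(f)$. For smooth classes,
(\ref{forms}) and (\ref{key}) say that the two sides have the same integral.
Hence
\begin{equation}\label{equal}
\Ga(f)Q_2(f)=\tfrac32|H_f|^2 .
\end{equation}

This extends to all $f\in\A$. Indeed the same argument applied to
$\Ga_2\ge0$ gives $\Hess_f(g,h)^2\le\Ga_2(f)\Ga(g)\Ga(h)$. If $f_j\to f$ in
the norms $\|\LL^k\cdot\|_2$, then $\Ga(f-f_j)$ and $\Ga_2(f-f_j)$ tend to
zero in $L^1(h^2\mu)$ for each $h\in\A$. So both sides of (\ref{equal})
converge locally almost everywhere along a subsequence.

Let $\Ga(f)(y)\ne0$. By (\ref{kato}) and (\ref{equal}), $H_f$ is parallel to
$\nabla f$. Adding $t(g-g(y))^2$ to $f$ leaves $\nabla f$ unchanged at $y$
and adds $2t\Ga(f,g)\nabla g-\frac23t\Ga(g)\nabla f$ to $H_f$. So $\nabla g$
is parallel to $\nabla f$ when $\Ga(f,g)\ne0$, and by linearity for all $g$.
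Thus $\Ga(g,h)=g'h'$ with $g'=\Ga(f,g)/\sqrt{\Ga(f)}$.

Put $b(g)=\LL g-g''$ and $s(g)=g''-\frac12b(g)$. Then
$H_g=\frac23s(g)\nabla g$, and (\ref{equal}) gives $Q_2(g)=\frac23s(g)^2$
where $g'\ne0$. Applying this to $g+tf$ removes the restriction. At a point
where $g'=0$ we have $\Ga_2(g)=g''^2$, and the identity reduces to
$b(g)=0$. Hence $b=\beta\partial$ with $\beta=b(f)/f'$. It follows that
$\Ga_2(g)=g''^2-\beta'g'^2$ and
\[
Q_2(g)=\tfrac23s(g)^2+(2-\beta'-\tfrac12\beta^2)g'^2 .
\]
This gives the equation for $\beta$. Choosing $g$ with $g''=0\ne g'$ at a
given point, we get $\beta'\le0$ from $\Ga_2\ge0$.
\end{proof}

Thus $|\beta|\ge2$, so the drift never vanishes. We next show that the
complement of $U$ cannot compensate for this. Let $\Pi=\lim_{t\to\infty}P_t$
be the projection onto $\ker\LL$.

\begin{proposition}\label{gap}
We have $-\LL\ge1$ on $(\ker\LL)^\perp$, and $\Pi((\LL f)^2)=0$ for all
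$f\in\A$.
\end{proposition}

\begin{proof}
For a smooth vector field $p\partial$ on $U$ put
$\dv(p\partial)=p'+\beta p$. Then $\dv(g\nabla f)=\Ga(f,g)+g\LL f$. This
expression is defined on all of $\Sigma$ and has integral zero. By a
partition of unity, the divergence of a field with compact support in $U$
has integral zero.

Let $0\le w\in\A$ vanish off $U$, let $V=p\partial$ with $|p|\le C\sqrt w$,
and let $g=g_1g_2$ with $g_i\in\A$. We claim that
\begin{equation}\label{stokes}
\int_{w>0}\dv(gV)=0
\end{equation}
whenever the integrand is integrable. Let $\chi$ be smooth and increasing,
equal to $0$ below $1$ and to $1$ above $2$. The field $\chi(w/\eta)gV$ has
compact support in $U$. Hence $|\int\chi(w/\eta)\dv(gV)|$ is at most a
constant times
\[
\Big(\eta^{-1}\int\chi'(w/\eta)\,g_1^2\,\Ga(w)\Big)^{1/2}
\Big(\int_{\eta\le w\le2\eta}g_2^2\Big)^{1/2}.
\]
The first bracket equals $-\int\chi(w/\eta)\dv(g_1^2\nabla w)$ and is
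bounded. The second tends to zero with $\eta$. This proves (\ref{stokes}).

For $V=\nabla f$ and $w=\Ga(f)$ we get $\int_{\Ga(f)=0}g\LL f=0$. So
$\LL f=0$ almost everywhere off $U$, and $\int_U\dv(g\nabla f)=0$.

Next, $w=Q_2(f)$ vanishes off $U$. In the interior of $\Sigma\setminus U$
this follows from the preceding paragraph. On $U$ the equation for $\beta$
gives $s'=(\LL f-3f)'-\frac32\beta s$ for $s=s(f)$. Multiplying by $s$, we
obtain
\[
\tfrac94\beta w=s\,(\LL f-3f)'-\tfrac34w' .
\]
The right side tends to zero at the boundary of $U$, where $\Ga$ vanishes.
Since $|\beta|\ge2$, so does $w$.

The vector field $Z=\beta^{-1}\partial$ is defined on all of $U$ and
satisfies
\[
|Z|\le\tfrac12,\qquad\dv Z=\tfrac32-2\beta^{-2}\in[1,\tfrac32],\qquad
\LL f\cdot Z=s(f)Z+\tfrac32\nabla f .
\]
Apply (\ref{stokes}) to $V=s(f)Z$ and $w=Q_2(f)$. On $U\cap\{w=0\}$ we have
$s(f)=0$, and $s(f)'=0$ almost everywhere by Proposition \ref{alg}. So the
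form
\[
I(g,h)=\int_U\dv(ghZ)=\int_U\big(gZ(h)+hZ(g)+gh\,\dv Z\big)
\]
vanishes when $g$ is a product and $h=\LL f$. It is continuous on the form
domain of $\E$, in which the products are dense. Hence $I(g,h)=0$ whenever
$h\perp\ker\LL$. Taking $g=h$ gives
$\|h\|_2^2\le\|h\|_2\,\E(h,h)^{1/2}$, the first assertion.

Finally let $h=\LL f$ and $k=\Pi(h^2)$. We have
$I(h^2,P_t(h^2))=I(hP_t(h^2),h)=0$, and in the limit
\[
0=I(h^2,k)=I(k,k)=\int_Uk^2\,\dv Z .
\]
So $k=0$ on $U$. As $h=0$ off $U$, we get $\|k\|_2^2=\int kh^2=0$.
\end{proof}

\section{Maximality of the volume and non-existence}\label{Sect7}

The inequality $Q_2\ge0$ is the curvature-dimension condition $CD(-2,3)$. It
implies an inequality of Li-Yau type, whose proof we recall from
\cite{BL,BG}.

\begin{lemma}\label{LY}
If $0\le u\in\A$ and $v=P_1u$, then
$\Ga(v)\le v\,(\frac73\LL v+\frac{13}2v)$.
\end{lemma}

\begin{proof}
Put $u_s=P_{1-s}u+\eta$ with $\eta>0$, and $\psi(s)=P_s(\Ga(u_s)/u_s)$. The
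chain rule gives $\psi'=2P_s(u_s\Ga_2(\log u_s))$. Use $Q_2\ge0$ and the
inequality $y^2\ge2\gamma y-\gamma^2$ for $y=\LL\log u_s$. This yields
\[
\psi'\ge-(4+\tfrac43\gamma)\psi+\tfrac43\gamma\,\LL v
-\tfrac23\gamma^2(v+\eta).
\]
Take $\gamma=-3-\frac3{2(1-s)}$, multiply by $(1-s)^2$, integrate over
$[0,1]$, and let $\eta\to0$.
\end{proof}

We can now complete point $(b)$.

\begin{theorem}\label{lower}
There is no sequence of compact theories with $c\downarrow1$ along which
$\Delta_1/a^2$ is bounded.
\end{theorem}

\begin{proof}
Suppose there is one, and form the limit as above. Since $\LL\ne0$, there is
an $f\in\A$ with $\LL f\ne0$. Put
\[
v=P_1(1-\LL)^{-1}\big((\LL f)^2\big).
\]
Then $v\in\A\cap L^1$ is non-negative and non-zero, and $\LL v\le v$.
Lemma \ref{LY} gives $\Ga(v)\le9v^2$, and Proposition \ref{gap} gives
$\Pi v=0$.

Fix once and for all a smooth even function $0\le F\le1$, equal to $0$ on
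$[-1,1]$ and to $1$ outside $[-2,2]$. Put $u_\eta=F(v/\eta)$ and
$V(\eta)=\mu\{v>\eta\}$. There is an absolute constant $C$ with
\begin{equation}\label{energy}
\E(u_\eta^2,u_\eta^2)\le C\,\mu\{\eta<v<2\eta\}.
\end{equation}
Also $\Pi(u_\eta^2)=0$, because $0\le u_\eta^2\le v/\eta$ and $\Pi$
preserves positivity. By Proposition \ref{gap} and (\ref{energy}),
$V(2\eta)\le C(V(\eta)-V(2\eta))$. Hence $V(\eta)\to\infty$ as $\eta\to0$.

On the other hand $V(\eta)\le\eta^{-1}\int v$. So there are arbitrarily
small $\eta$ with $V(\eta)\le3V(2\eta)$. For such an $\eta$ write
$V=V(\eta)$. The spectral measure of $u_\eta^2$ for $-\LL$ is supported in
$[1,\infty)$. It has mass at least $V/3$ and first moment at most $CV$, so
it gives mass at least $V/6$ to $[1,6C]$. Therefore
\[
\|u_\eta\|_2^2\le V,\qquad\|M(u_\eta^2)\|_2^2\ge\kappa_0V
\]
with an absolute constant $\kappa_0>0$.

By Proposition \ref{space}, we can approximate $u_\eta$ as closely as we
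wish by a real sequence $u\in\D$ with $\|u\|_\infty\le C_F$. Put
$g=C_F^{-2}\,u\circ u$. By Lemma \ref{prod}, for a set of indices belonging
to the ultrafilter,
\[
\|g\|_\infty\le1,\qquad\|g\|_1\le2C_F^{-2}Vm,\qquad
\|Mg\|^2\ge\tfrac12\kappa_0C_F^{-4}Vm .
\]
Take $\kappa_0/4C_F^2$ as the absolute constant left open in
Section \ref{Sect5}. Then $2C_F^{-2}Vm$ is a $\kappa$-volume. For
$V>C_F^2$ it exceeds $2m$, contrary to the choice of $m$.
\end{proof}

Theorems \ref{upper} and \ref{lower} together exclude every sequence of
compact theories with $c\downarrow1$. We have thus proved our main result.

\begin{theorem}\label{main}
There is a $\delta>0$ such that no compact unitary two-dimensional conformal
field theory has central charge $c$ with $1<c<1+\delta$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{B} D. Bakry, \emph{Transformations de Riesz pour les semi-groupes
sym\'etriques II}, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math.
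1123, Springer, 1985.

\bibitem{BCLS} D. Bakry, T. Coulhon, M. Ledoux, L. Saloff-Coste,
\emph{Sobolev inequalities in disguise}, Indiana Univ. Math. J. {\bf 44}
(1995).

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and Geometry of
Markov Diffusion Operators}, Springer, 2014.

\bibitem{BL} D. Bakry, M. Ledoux, \emph{A logarithmic Sobolev form of the
Li-Yau parabolic inequality}, Rev. Mat. Iberoam. {\bf 22} (2006).

\bibitem{BG} F. Baudoin, N. Garofalo, \emph{Perelman's entropy and doubling
property on Riemannian manifolds}, J. Geom. Anal. {\bf 21} (2011).

\bibitem{BLLT} N. Benjamin, K. Langhoff, W. Li, J. Thaler,
\emph{Constraining the spectral gap of 2d CFTs just above $c=1$},
arXiv:2611.07011.

\bibitem{CIZ} A. Cappelli, C. Itzykson, J.-B. Zuber, \emph{The $A$-$D$-$E$
classification of minimal and $A_1^{(1)}$ conformal invariant theories},
Commun. Math. Phys. {\bf 113} (1987).

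\bibitem{D} J. Dixmier, \emph{Von Neumann Algebras}, North-Holland, 1981.

\bibitem{EL} L. Eberhardt, N. Levine, \emph{Classification of $c=1$ CFTs},
arXiv:2609.16111.

\bibitem{FF} B. L. Feigin, D. B. Fuchs, \emph{Representations of the
Virasoro algebra}, in: Representation of Lie Groups and Related Topics,
Gordon and Breach, 1990.

\bibitem{FL} A. L. Fitzpatrick, W. Li, \emph{Improving modular bootstrap
bounds with integrality}, arXiv:2308.08725.

\bibitem{FQS} D. Friedan, Z. Qiu, S. Shenker, \emph{Conformal invariance,
unitarity, and critical exponents in two dimensions}, Phys. Rev. Lett.
{\bf 52} (1984).

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb, B. Simon, \emph{Phase
transitions and reflection positivity I}, Commun. Math. Phys. {\bf 62}
(1978).

\bibitem{G} P. Ginsparg, \emph{Curiosities at $c=1$}, Nucl. Phys. B
{\bf 295} (1988).

\bibitem{GW} R. Goodman, N. R. Wallach, \emph{Projective unitary
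positive-energy representations of ${\rm Diff}(S^1)$}, J. Funct. Anal.
{\bf 63} (1985).

\bibitem{GRW} K. Graham, I. Runkel, G. M. T. Watts, \emph{Minimal model
boundary flows and $c=1$ CFT}, arXiv:hep-th/0101187.

\bibitem{KL} Y. Kawahigashi, R. Longo, \emph{Classification of
two-dimensional local conformal nets with $c<1$ and 2-cohomology vanishing
for tensor categories}, Commun. Math. Phys. {\bf 244} (2004).

\bibitem{KS} M. Kontsevich, Y. Soibelman, \emph{Homological mirror symmetry
and torus fibrations}, arXiv:math/0011041.

\bibitem{KPV} S. R. Kousvos, A. Piazza, A. Vichi, \emph{The Virasoro
bootstrap: from the $c\sim1$ desert to coupled Potts}, arXiv:2611.03565.

\bibitem{Le} M. Ledoux, \emph{L'alg\`ebre de Lie des gradients it\'er\'es
d'un g\'en\'erateur markovien}, Ann. Sci. \'Ecole Norm. Sup. {\bf 28}
(1995).

\bibitem{N} Y. Nakayama, \emph{What crossing symmetry forbids just above
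$c=1$}, arXiv:2611.03217.

\bibitem{OW} H. Ooguri, Y. Wang, \emph{Universal bounds on CFT distance
conjecture}, arXiv:2405.00674.

\bibitem{PRER} D. Pappadopulo, S. Rychkov, J. Espin, R. Rattazzi,
\emph{Operator product expansion convergence in conformal field theory},
Phys. Rev. D {\bf 86} (2012).

\bibitem{RW} D. Roggenkamp, K. Wendland, \emph{Limits and degenerations of
unitary conformal field theories}, arXiv:hep-th/0308143.

\bibitem{S} G. Segal, \emph{The definition of conformal field theory}, in:
Topology, Geometry and Quantum Field Theory, Cambridge Univ. Press, 2004.

\end{thebibliography}
\end{document}
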